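\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sgn{\operatorname{sgn}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\av#1{\langle #1\rangle}
\def\step#1{\medskip\noindent{\it #1}}
\begin{document}

\title{A rough shore that always comes back:\\
time-periodic vortex patches with nowhere analytic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The vorticity contours of a steady planar ideal flow are analytic away from
stagnation points, and the same has been conjectured for time-periodic and
quasi-periodic flows. We show that this is false for flows with bounded
vorticity. We construct time-periodic solutions of the Euler equation in a disc
whose vorticity takes two values, separated by a closed curve that is $C^\infty$
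but, at every instant, nowhere analytic. For any $r$, the curve can instead be
made $C^r$ and nowhere $C^\infty$. In the whole plane we obtain such vortex
patches that are periodic in a rotating frame. The proof uses Lagrangian
variables, where no derivative is lost, and recurrence relations for Taylor
coefficients estimated in a Banach algebra.
\end{abstract}

\section{Introduction}

Little is known about two-dimensional ideal flow at large times. In a much
discussed scenario, the fine structure of the vorticity is mixed away and leaves
a flow that mixes no further, in the sense that its vorticity stays in a compact
subset of $L^2$. Steady, time-periodic and quasi-periodic flows are of this kind.
The steady ones have a hidden regularity. Fluid particles move analytically in
time even if the velocity is only $C^{1,\gamma}$ \cite{Se,Sh12,FZ}, and in a
steady flow they run along the vorticity contours. These contours are therefore
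analytic away from stagnation points (see also \cite{Na}). In Shnirelman's
conjectural picture of the large-time dynamics, analyticity of the contours
extends to the non-mixing flows with bounded vorticity, beginning with the
periodic and quasi-periodic ones; see \cite{Sh13} and the discussion of partial
analyticity in the list of open problems \cite{KMS}. Here we show that it already
fails for a time-periodic flow with a single contour, arbitrarily close to a
circle. By a contour we mean the boundary of a set $\{\omega>{\rm const}\}$,
where $\omega$ is the vorticity.

For vortex patches, the available evidence favoured analyticity. The uniformly
rotating patches of Burbea \cite{Bu} were shown to be $C^\infty$ near the disc by
Hmidi, Mateu and Verdera \cite{HMV}, and analytic by Castro, C\'ordoba and
G\'omez-Serrano \cite{CCG}. Hassainia, Masmoudi and Wheeler \cite{HMW} obtained
analyticity along global branches. Patches that change their shape periodically
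or quasi-periodically involve small divisors. They have been constructed by
Berti, Hassainia and Masmoudi \cite{BHM} near ellipses, by Hassainia and Roulley
\cite{HR} in a disc, and in several other settings \cite{HHM,FHM,Ga}. These
works, the closest to ours, keep away from resonances by excluding parameters,
and they bound the regularity of the boundary from below. We know of no earlier
periodic or quasi-periodic patch with a regular boundary that was shown not to be
analytic.

Following Frisch and Zheligovsky \cite{FZ}, we pass to Lagrangian variables,
where the Euler equation loses no derivative. To prove the analyticity of
trajectories, they expand in a power series in time and bound the
coefficients recursively in a Banach algebra. We also expand, but to finite
order and in the amplitude of a short wave. Seen from a boundary particle, a short wave of
infinitesimal amplitude on an analytic patch oscillates at half the vorticity
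jump, up to an exponentially small error. We find that a finite amplitude lowers
this frequency, however many longer waves the patch already carries. Hence, for
suitable fixed frequencies, infinitely many waves can be brought into resonance
one after another, with amplitudes that decay slowly.

The constant frequency of waves on a flat or circular interface, and its cubic
correction, are known from Dritschel \cite{Dr} and Biello and Hunter \cite{BH}.
Exciting one mode at a time recalls P\"oschel's construction of almost periodic
solutions \cite{Po}, although no new frequency is introduced here. The moving
frame and the Newton iteration are standard in KAM theory \cite{Ze,LGJV}.
In Section~\ref{s:eq} we write down the equations and linearize them. The theorem
is stated and proved in Section~\ref{s:rough}. Its scope is discussed in
Section~\ref{s:end}.

\section{The equations of a moving contour \dots}\label{s:eq}

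We identify the plane with $\mathbb C$. The fluid fills the disc $|x|<R$, where
$2\le R\le\infty$. Its vorticity is $2c+1$ in a simply connected patch $P(t)$ and
$2c$ outside, with $c$ a real constant. The velocity is $u=i\nabla\Psi$, where
$$\Psi(x)=\frac c2|x|^2+\int_PG(x,y)\,dy,\qquad
G(x,y)=\frac1{2\pi}\log\frac{|x-y|}{|1-x\bar y/R^2|}.$$
Let $z(\alpha)$ parametrize $\partial P$ counterclockwise. A prime on a function
of $\alpha$ denotes $\partial_\alpha$, and $\Delta f=f(\beta)-f(\alpha)$. By
Green's formula, $u(z(\alpha))=icz+F(z)$ with $F=F_{\rm free}+F_{\rm wall}$,
\begin{gather}
F_{\rm free}=-\frac1{2\pi}\oint\log|\Delta z|\,z'(\beta)\,d\beta,\quad
\text{that is,}\quad
\overline{F_{\rm free}}=\frac1{4\pi}\oint\frac{\overline{\Delta z}}{\Delta z}\,
z'(\beta)\,d\beta,\label{free}\\
F_{\rm wall}=\frac1{4\pi}\oint
\frac{|z(\beta)|^2z'(\beta)}{R^2-\bar z(\alpha)z(\beta)}\,d\beta.\label{wall}
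\end{gather}
A simple closed $C^2$ curve whose points move with this velocity defines a
Yudovich solution of the Euler equation \cite[Ch.~8]{MB}.

We seek a function $z(\alpha,\tau)$ on $\T^2=(\mathbb R/2\pi\Z)^2$ such that the
boundary particles follow the paths $t\mapsto z(\alpha+\Omega t,\nu t)$. The flow
then has period $2\pi/\nu$. Put $D=\Omega\partial_\alpha+\nu\partial_\tau$ and
let $\av\cdot$ be the mean over $\T^2$. With $\Omega$ and $\nu$ given, the
equations for $y=(z,c)$ are $\cE(y)\equiv(E,\mathcal A)=0$, where
\begin{equation}
E=Dz-icz-F(z),\qquad \mathcal A=\tfrac12\big(1-\av{\Im\bar zz'}\big).\label{E}
\end{equation}
The second equation fixes the area. The circle $z=e^{i\alpha}$ is a solution,
with $c=c_0\equiv\Omega-\frac12$.

Fourier modes are labelled by $k=(m,l)\in\Z^2$, and we set $|k|=|m|+|l|$ and
$\sigma_k=\Omega m+\nu l$. Let $\Lambda$ be the Fourier multiplier
$$\Lambda_k=i\big(\sigma_k-\tfrac12\sgn m\big).$$
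We decompose complex functions $h$ in the frame of the curve:
$$h=z'\big(h^\parallel+ih^\perp/g\big),\qquad g=|z'|^2,\qquad
h^\parallel=\Re(h/z'),\qquad h^\perp=\Im(\bar z'h).$$
We shall also use the divided difference
$q(\alpha,\beta,\tau)=\Delta z/(e^{i\beta}-e^{i\alpha})$.

\step{Lemma.} Let $z$ be smooth and $C^2$-close to the circle. Let $(\zeta,\dot c)$
be a variation of $(z,c)$, and put $\xi=\zeta^\parallel$, $\eta=\zeta^\perp$. Then
$d\mathcal A=\av\eta$ and $dE=h+\mathcal R$, where
\begin{align}
h^\perp&=\Lambda\eta+S_1\eta-\dot c\,\Re(\bar z'z),\label{nor}\\
h^\parallel&=D\xi-b\eta-S_2\eta+\dot c\,\Im(z/z'),\label{tan}\\
\mathcal R&=\xi E'-iz'g^{-2}\eta\,\Re(\bar z'E').\label{rem}
\end{align}
Here $b$ is a real function and
$S_j\eta=\oint S_j(\alpha,\beta,\tau)\eta(\beta,\tau)\,d\beta$, with smooth real
kernels.

\step{Proof.} The formula for $d\mathcal A$ follows from an integration by parts.
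Since $F$ commutes with reparametrizations, the variation $\zeta=z'\xi$ gives
$dE=z'D\xi+\xi E'$. The terms in $\dot c$ are the components of $-i\dot cz$. It
remains to treat $\zeta=iz'\eta/g$ with $\dot c=0$.

We vary the identity $\Im(\bar z'E)=\Im(\bar z'Dz)-\partial_\alpha\Psi(z)$. On
the curve $i\nabla\Psi=Dz-E$, and the variation of $\Psi$ at a fixed point $x$ is
$-\oint G(x,z(\beta))\eta(\beta)\,d\beta$. This yields
$$\Im(\bar z'\,dE)=D\eta+\partial_\alpha\oint
G(z(\alpha),z(\beta))\,\eta(\beta)\,d\beta+\Im(\bar\zeta E').$$
Convolution with $\frac1{2\pi}\log|e^{i\alpha}-e^{i\beta}|$ has the symbol
$-1/(2|m|)$ for $m\ne0$. We obtain \eqref{nor} and \eqref{rem}, with
$2\pi S_1=\partial_\alpha\log|q/(1-z(\alpha)\bar z(\beta)/R^2)|$.

For the tangential component, we vary the first formula in \eqref{free} and
integrate by parts:
$$dF_{\rm free}=\frac i{2\pi}\oint
\frac{\eta(\beta)-\Im\big(\bar z'(\beta)\zeta(\alpha)\big)}{\overline{\Delta z}}\,d\beta,
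\qquad\text{where}\quad
\frac{z'(\alpha)}{\Delta z}=\frac12\cot\frac{\beta-\alpha}2-\frac i2
-\partial_\alpha\log q.$$
Split the integral into two principal values. The one containing $\zeta(\alpha)$
is a pointwise multiple of $\eta$. In the other, the cotangent contributes to the
normal component only. The variation of $F_{\rm wall}$ is a pointwise multiple of
$\eta$ plus an integral of $\eta$ against a smooth kernel. Finally,
$(D\zeta-ic\zeta)^\parallel=(c-\Im(Dz'/z'))\,\eta/g$. This proves \eqref{tan}.
\hfill$\square$

\medskip
For functions on $\T^2$ or $\T^3$ and $0\le\rho\le1/10$ we use the norms
$$\|f\|_\rho=\sum_ke^{\rho|k|}|f_k|,\qquad
|f|_\rho=\sum_k(1+|k|)^4e^{\rho|k|}|f_k|.$$
Both are Banach algebra norms, invariant under complex conjugation. For tuples we
add the norms of the entries. We only consider $z$ and $\zeta$ with the symmetry
$z(-\alpha,-\tau)=\bar z(\alpha,\tau)$. Then $\eta$, $E^\parallel$ and
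$h^\parallel$ are even, while $\xi$, $E^\perp$ and $h^\perp$ are odd. Let
$\cU_\rho$ be the set of such $y$ with $|z-e^{i\alpha}|_\rho<\varepsilon_0$ and
$|c-c_0|<1$, where $\varepsilon_0$ is small.

The divided difference of $e^{im\alpha}$ is a sum of $|m|$ monomials of degree at
most $|m|+1$. Thus $q-1$ and its derivatives up to the third order are small in
$\|\cdot\|_\rho$ on $\cU_\rho$. We can therefore expand $\log q$, $1/z'$ and the
denominator in \eqref{wall}. By the formulas above, $\cE$, $1/z'$, $b$, $b'$ and
the kernels $S_j$ are convergent power series in $z-e^{i\alpha}$, its conjugate
and $c$. As maps from $(\cU_\rho,|\cdot|_\rho)$ to the norm $\|\cdot\|_\rho$, they
have bounded derivatives of each order, uniformly in $\rho$.

\section{\dots\ and their rough periodic solutions}\label{s:rough}

A curve close to the circle is a polar graph $|x|=\varrho(\theta,t)$. The
regularity of $\varrho$ in $\theta$ is that of the curve itself, whatever its
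parametrization. The negative answer announced in the Introduction is the
following statement.

\step{Theorem.} Let $2\le R\le\infty$, let $r\ge4$ be an integer and let
$\varepsilon>0$. For each of the two properties below there exist $\Omega,\nu>0$
and a solution $(z,c)$ of \eqref{E}, with $\|z-e^{i\alpha}\|_{C^r}<\varepsilon$,
that has this property:
\begin{itemize}
\item[(a)] $\varrho$ is $C^r$, but for every $t$ the function $\varrho(\cdot,t)$
is $C^{2r+100}$ on no interval;
\item[(b)] $\varrho$ is $C^\infty$, but for every $t$ the function
$\varrho(\cdot,t)$ is real analytic on no interval.
\end{itemize}
Thus $2c+1_{P(t)}$ is the vorticity of a time-periodic Euler flow whose only
contour is nowhere analytic. The rotated set $e^{-ict}P(t)$ is a vortex patch in
irrotational fluid, with the same boundary regularity.

\step{Proof.} The last sentence holds because $F$ commutes with rotations. For the
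rest, we first choose frequencies for which $\Lambda$ has a sparse sequence of
very small eigenvalues, all of one sign. We then show that any of them, if it is
far enough in the sequence, can be used to add a wave to a given analytic
solution. Doing this infinitely often produces the rough solution. Throughout,
$A=2r+100$ and
$$w(m)=m^{-A}\ \text{ in case (a)},\qquad w(m)=m^{-A-\log m}\ \text{ in case (b)}.$$
We write $\asymp$ for equality up to bounded positive factors.

\step{1. The frequencies.} There exist $\Omega,\nu,\kappa>0$ and a sequence of
modes $K_j=(M_j,L_j)$ with $M_j\to+\infty$, called resonances, such that
\begin{align}
&|\sigma_k|\ge\kappa/(1+|m|)&&\text{for }k\ne0,\label{d1}\\
&|\sigma_k-\tfrac12|\ge\kappa/(1+|m|)&&\text{for }k\notin\{K_j\},\label{d2}\\
&0<\delta_j\equiv\tfrac12-\sigma_{K_j}\asymp w(M_j),\quad M_{j+1}\asymp1/\delta_j
&&\text{for all }j,\label{d3}\\
&\sigma_k\ne\tfrac12(1-R^{-2m})&&\text{for }m\ge1.\label{d4}
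\end{align}

To see this, put $\lambda_k=m+\sqrt2\,l$. Since $|m^2-2l^2|\ge1$, we have
$|\lambda_k|\ge1/(2|m|+1)$ for $k\ne0$. Since $1/\sqrt2$ has bounded partial
quotients, every interval of length $s\le1$ contains some $\lambda_k$ with
$1/s\le m\le C/s$. Take $\lambda_{K_1}\in[1,2]$ with $M_1$ large. Given $K_j$, put
$w_j=w(M_j)$ and $I_j=\lambda_{K_j}+[w_j,2w_j]$. Choose $\lambda_{K_{j+1}}$ in the
first or in the third quarter of $I_j$, with $M_{j+1}\asymp1/w_j$. The two choices
give disjoint intervals $I_{j+1}\subset I_j$, so that uncountably many points
$x\in\bigcap I_j$ can be reached. Define $\Omega$ and $\nu$ by
$\sigma_k=\lambda_k/(2x)$. Then \eqref{d1} and \eqref{d3} hold, and \eqref{d4}
excludes only countably many $x$.

For \eqref{d2}, let $j$ be the first index with $|m|\le1/(16w_j)$. Then
$$|\lambda_k-\lambda_{K_j}|\ge(2|m|+2M_j+1)^{-1}\ge4w_j\ge2|x-\lambda_{K_j}|,$$
and hence $|\lambda_k-x|\ge\frac12(2|m|+2M_j+1)^{-1}$. Either $j=1$, or
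$M_j\le C|m|$ by the minimality of $j$. This proves \eqref{d2}.

The frequencies are now fixed for good. All the numbers $|\sigma_k\pm\frac12|$, and
$|\sigma_k|$ for $k\ne0$, are at least a constant times $w(1+|m|)$. Consequently,
for small $s>0$,
\begin{equation}
\Theta(s)\equiv1+\sup_{k\ne0}\frac{e^{-s|m|}}{|\Lambda_k|}\le C\,w(1/s)^{-C}.
\label{Theta}
\end{equation}

\step{2. Nondegenerate solutions.} The system \eqref{nor}--\eqref{tan} is
triangular. To solve it with prescribed $h$ and $\av\eta$, one inverts the operator
$$\cL_y(\eta,\dot c)=\big(h^\perp,\av{h^\parallel},\av\eta\big),$$
which does not involve $\xi$, and then finds $\xi$ by inverting $D$ on functions
of zero mean. Substitute $\eta=\eta_0+\Lambda^{-1}f$, with $f$ real and odd and
$\eta_0\in\mathbb R$. This turns $\cL_y$ into an operator $\cT_y$ on the space
$X_\rho$ of triples $(f,\eta_0,\dot c)$ with $\|f\|_\rho<\infty$. A kernel with
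finite norm $\|\cdot\|_s$ damps the mode $k$ of its argument by $e^{-s|m|}$, and
so does the functional $\eta\mapsto\av{b\eta}$. Hence $\cT_y$ is bounded, and
\begin{equation}
\|\cT_y-\cT_{\hat y}\|_{X_\rho\to X_\rho}\le C\,\Theta(s)\,|y-\hat y|_s
\qquad(y,\hat y\in\cU_s,\ \ s>0,\ \ 0\le\rho\le s).\label{lip}
\end{equation}

We call an analytic solution $y\in\cU_0$ \emph{nondegenerate} if $\cT_y$ is
invertible on $X_0$. It is then invertible on $X_\rho$, with a uniform bound, for
all small $\rho$. Indeed, for some $s>0$ the matrix entry of $\cT_y-{\rm Id}$
between the modes $k$ and $\hat k$ is $O(e^{-s(|m|+|\hat m|+|l-\hat l|)})$, the two
scalars being counted as modes $0$. So the conjugate of $\cT_y$ by the weight
$e^{\rho|k|}$ tends to $\cT_y$ in norm as $\rho\to0$.

The circle is nondegenerate. There $\cT$ maps $(\eta_0,\dot c)$ to
$({\rm const}\cdot\eta_0-\dot c,\eta_0)$ and is diagonal in $f$. Its entries are
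$1$ for $m=0$ and $1+\frac12R^{-2m}/(\sigma_k-\frac12)$ for $m\ge1$. They tend to
$1$, and by \eqref{d4} none is zero.

The effect of a finite amplitude will be measured by the number
\begin{equation}
\Gamma=\av{g^{-2}}+\sum_k\frac{|b_k|^2}{\frac14-\sigma_k^2},\label{Gamma}
\end{equation}
which is finite for analytic $y$. The modes $\pm K_j$ can contribute large terms,
but these terms are positive by \eqref{d3}. By \eqref{d2}, the negative terms have
a total modulus of at most $\kappa^{-1}\sum_{k\ne0}(1+|m|)|b_k|^2$. On the circle
$g=1$ and $b$ is constant. We can thus fix $\varepsilon_0$ so small that
\begin{equation}
\Gamma\ge\tfrac12\quad\text{for every analytic }y\in\cU_0.\label{pos}
\end{equation}

Steps 3--5 establish the following claim. In it, $K=(M,L)$ runs through the
resonances, $\delta=\frac12-\sigma_K$ and $\varphi=M\alpha+L\tau$. Note that
$|K|=O(M)$ and $\delta=O(M^{-A})$.

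\step{Claim.} Let $Y=(Z,c_Z)\in\cU_0$ be a nondegenerate analytic solution. For
every sufficiently large resonance there are a nondegenerate analytic solution
$Y_*=(Z_*,c_*)$ and a number $a\asymp\sqrt\delta/M$ such that, as $M\to\infty$,
\begin{equation}
|Y_*-Y|_{1/M}=O(M^6a),\qquad Z_*-Z=O(a),\qquad
\Im\big(\bar Z'(Z_*-Z)\big)=2a\cos\varphi+o(a).\label{claim}
\end{equation}
The last two estimates are uniform on $\T^2$. Constants may depend on $Y$, but
not on $K$.

\step{3. Recurrence relations.} Let $\tilde\Lambda$ be $\Lambda$ with the two
eigenvalues $\Lambda_{\pm K}=\mp i\delta$ replaced by $\pm i$. Define
$\tilde\cL_y$, $\tilde\cT_y$ and $\tilde\Theta$ with $\tilde\Lambda$ in place of
$\Lambda$. Then
\begin{equation}
\tilde\cL_y(\eta,\dot c)=\cL_y(\eta,\dot c)+(1+\delta)\,\eta_K\,e,\qquad
e=(-2\sin\varphi,0,0),\label{rank}
\end{equation}
and \eqref{lip} holds with tildes. Moreover,
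\begin{equation}
\tilde\Theta(s)=O(M)\quad\text{for }s\asymp1/M.\label{tTheta}
\end{equation}
For the nonresonant modes this follows from \eqref{d1} and \eqref{d2}. The earlier
resonances have $1/\delta_j=O(M)$ by \eqref{d3}. The later ones have $M_j\ge M^2$,
so that $e^{-sM_j}/w(M_j)$ is bounded.

As $Y$ is analytic and fixed, $\tilde\cT_Y-\cT_Y$ is exponentially small in $M$.
So $\tilde\cT_Y$ has an inverse on $X_\rho$ that is bounded uniformly for small
$\rho$ and large $M$.

In this step and the next, frames and coefficients are those of $Y$. Put
$H=-2iZ'g^{-1}\sin\varphi$, so that $H^\perp=-2\sin\varphi$ and $H^\parallel=0$.
We solve the equation
\begin{equation}
\cE(y)=\mu\,(H,0),\qquad\mu=(1+\delta)\big(a-(z-Z)^\perp_K\big)\label{mod}
\end{equation}
by a power series $y=Y+\sum_{n\ge1}a^ny^{(n)}$ in a real parameter $a$. Write
$y^{(n)}=(z^{(n)},c^{(n)})$ and $\eta^{(n)}=(z^{(n)})^\perp$, and let $\cE_p$ be
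the symmetric $p$-linear Taylor terms of $\cE$ at $Y$. The recurrence relations are
\begin{equation}
\cE_1y^{(n)}+(1+\delta)\eta^{(n)}_K(H,0)=
\begin{cases}(1+\delta)(H,0),&n=1,\\[1mm]
\displaystyle-\sum_{p\ge2}\ \sum_{n_1+\dots+n_p=n}
\cE_p\big(y^{(n_1)},\dots,y^{(n_p)}\big),&n\ge2.\end{cases}\label{rec}
\end{equation}
Since $Y$ is a solution, $\mathcal R=0$ in the Lemma, and the left side is inverted
as in Step~2, by means of $\tilde\cT_Y^{-1}$. If we give up a width $\asymp1/M$,
then $\tilde\Lambda^{-1}$ costs a factor $O(M)$, so does $D^{-1}$, and the passage
from $\|\cdot\|$ to $|\cdot|$ costs $O(M^4)$. We start from $\|H\|_{4/M}=O(1)$. By
induction, for any fixed $N$,
\begin{equation}
|y^{(n)}|_{3/M}=O(M^{12n-6}),\qquad1\le n\le N.\label{crude}
\end{equation}

From now on $y(a)$ is the series truncated at an order $N\ge9$ to be fixed later,
and $\mu(a)$ is the polynomial that \eqref{mod} associates with it. For
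$a=O(\sqrt\delta)$ we have $M^{12}a=O(\delta^{1/3})$. Therefore
\begin{equation}
\|\cE(y(a))-\mu(a)(H,0)\|_{3/M}=O(\delta^{N/3}),\label{res}
\end{equation}
and the derivative of this error in $a$ is $O(M^{12}\delta^{N/3})$. We have to
find a nonzero root of $\mu$.

\step{4. The first three coefficients.} We call a quantity \emph{negligible} if it
is $O(e^{-sM})$ in $\|\cdot\|_\rho$ for some $s,\rho>0$ independent of $M$. A
\emph{harmonic} $n$ of size $O(M^p)$ is a function $fe^{in\varphi}$ whose amplitude
satisfies $\|f\|_\rho=O(M^p)$ for some such $\rho$. We may decrease $\rho$ finitely
many times. Negligible terms then stay negligible under all operations in
\eqref{rec}, and we omit them. We shall prove that
\begin{equation}
\eta^{(1)}_K=1+\delta,\qquad\eta^{(2)}_K=0,\qquad
\eta^{(3)}_K=-\tfrac12M^2\big(\Gamma+o(1)\big).\label{three}
\end{equation}

Consider first the linear problem in \eqref{rec}. If the right side is a harmonic
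$0$, the solution is a harmonic $0$ of the same size. If the right side $h$
consists of harmonics $\pm n\ne0$, all means and all terms with $S_j$ are
negligible, so that
$$\dot c=0,\qquad\eta=\tilde\Lambda^{-1}h^\perp,\qquad
\xi=D^{-1}(h^\parallel+b\eta).$$
Here the mode $k$ of an amplitude is divided by a symbol evaluated at $nK+k$. The
modes $|k|\ge\sqrt M$ contribute less than any power of $M$, because the amplitudes
decay exponentially and $1/w$ grows slowly. For $|k|<\sqrt M$ we meet three
divisors:
\begin{equation}
\sigma_{K+k}=\tfrac12+\sigma_k-\delta,\qquad
\sigma_{2K+k}-\tfrac12=\tfrac12+\sigma_k-2\delta,\qquad
\sigma_{2K+k}=1+\sigma_k-2\delta.\label{div}
\end{equation}
The first two are $(\frac12+\sigma_k)(1+o(1))$ uniformly, since
$\delta=o(w(1+\sqrt M))$. Dividing by them preserves the size of a harmonic. The
third has modulus at least ${\rm const}/M$ by \eqref{d1}. For fixed $k$ its limit
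$1+\sigma_k$ is not zero, since otherwise this bound would give
$\delta\ge{\rm const}/M$. By dominated convergence, dividing by it costs a factor
$o(M)$.

At the first order we find $c^{(1)}=0$, $\eta^{(1)}=2(1+\delta)\cos\varphi$ and
\begin{equation}
z^{(1)}=(1+\delta)Z'\big(Ue^{i\varphi}+Ve^{-i\varphi}\big),\qquad
U=W+i/g,\quad V=\overline W+i/g.\label{z1}
\end{equation}
The amplitude $W$ converges, in a fixed norm $\|\cdot\|_\rho$, to
$(D+\frac i2)^{-1}b$. In particular $z^{(1)}$ has size $O(1)$, and by \eqref{Gamma}
\begin{equation}
\av{W^2-g^{-2}}\to-\Gamma.\label{W}
\end{equation}

We turn to the nonlinear terms. In the second formula \eqref{free} with
$z=Z+\zeta$, write
$z'(\beta)/\Delta z=Z'(\beta)/\Delta Z+\partial_\beta\log(1+\Delta\zeta/\Delta Z)$
and integrate by parts. Up to terms that are constant or linear in $\zeta$,
\begin{equation}
\overline{F_{\rm free}(Z+\zeta)}=-\frac1{4\pi}\oint
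\log\Big(1+\frac{\Delta\zeta}{\Delta Z}\Big)\,(\bar Z'+\bar\zeta')(\beta)\,d\beta.
\label{log}
\end{equation}
So we need the integrals
$$I_p=\oint\big(f_0e^{in_0\varphi}\big)(\beta)\,
\prod_{j=1}^p\frac{\Delta(f_je^{in_j\varphi})}{\Delta Z}\,d\beta$$
for amplitudes of size $O(1)$. Put $\beta=\alpha+s$. The integrand is holomorphic
in a fixed strip $|\Im s|\le s_0$, also when $(\alpha,\tau)$ is slightly complex.
Move the contour to $\Im s=-s_0$ and multiply out the differences. Each term
contains a factor $e^{inMs}$ and has a pole of order at most $p$ at $s=0$. Terms
with $n<0$ are negligible, and terms with $n=0$ are $O(1)$. For $n>0$ we move the
contour to $\Im s=s_0$ and collect the residue. Thus $I_p$ is a harmonic
$n_0+\dots+n_p$. For $p=1$ it has size $O(1)$, and it is negligible when
$n_0(n_0+n_1)>0$. For $p\ge2$ its amplitude is
\begin{equation}
2\pi i\,\frac{(iM)^{p-1}}{(p-1)!}\,\chi\,\frac{f_0\cdots f_p}{(Z')^p}+O(M^{p-2}),
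\quad
\chi(n_0;n_1,\dots,n_p)=\!\!\sum_{J\subset\{1,\dots,p\}}\!\!(-1)^{p-|J|}
\Big(n_0+\sum_{j\in J}n_j\Big)_+^{p-1}.\label{Ip}
\end{equation}

Let $F_2$ and $F_3$ be the quadratic and cubic Taylor terms of $F$ at $Z$. The
quadratic part of \eqref{log} consists of an $I_1$, with a factor $M$ from
$\bar\zeta'$ when $n_0\ne0$, and an $I_2$ with $n_0=0$. Now $\chi(0;n_1,n_2)=0$
whenever $n_1n_2\ge0$. For arguments of size $O(1)$ we conclude that
\begin{itemize}
\item[(i)] $F_2$ always has size $O(M)$;
\item[(ii)] the harmonics $\pm2$ that $F_2$ produces from harmonics $\pm1$ have
size $O(1)$;
\item[(iii)] $F_2$ has size $O(1)$ if one of its arguments is a harmonic $0$.
\end{itemize}
The wall term \eqref{wall} obeys these bounds too, and it contributes $O(M)$ to
$F_3$. Indeed, it contains a single derivative, which falls on a function of
$\beta$, and the harmonics in $\beta$ must add up to zero.

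By (i), (ii) and the discussion of \eqref{div}, $z^{(2)}$ consists of a harmonic
$0$ of size $O(M)$ and harmonics $\pm2$ of size $o(M)$, and $c^{(2)}=O(M)$. (The
quadratic term of $\mathcal A$ is also $O(M)$.) So $\eta^{(2)}_K$ is negligible. At
the third order the first component of the right side of \eqref{rec} is
$$2F_2(z^{(1)},z^{(2)})+ic^{(2)}z^{(1)}+F_3(z^{(1)},z^{(1)},z^{(1)}).$$
By (i) and (iii), its first two terms are $o(M^2)$. In the last term, the only
nonzero values of $\chi$ that occur are, up to permutations,
$$\chi(-1;1,1)=\chi(1;-1,-1)=1,\qquad\chi(0;1,1,-1)=-1,\qquad\chi(0;1,-1,-1)=1.$$
Inserting \eqref{z1} and \eqref{Ip} into \eqref{log} gives, up to $O(M)$,
$$\overline{F_3}=\frac{iM^2}4\bar Z'\Big(U^2(\overline U-V)e^{i\varphi}
+V^2(U-\overline V)e^{-i\varphi}\Big)
=\frac{M^2}{2g}\bar Z'\big(U^2e^{i\varphi}-V^2e^{-i\varphi}\big).$$
The amplitude of $e^{i\varphi}$ in $F_3^\perp=-\Im(Z'\overline{F_3})$ is therefore
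$$\tfrac i4M^2\big(U^2+\overline V^2\big)+O(M)=\tfrac i2M^2(W^2-g^{-2})+O(M).$$
On the left side of \eqref{rec}, the mode $K$ of the normal component is
$i\eta^{(3)}_K$, up to a negligible term. With \eqref{W}, this proves \eqref{three}.

\step{5. An exact solution.} Put $\hat a=(2\delta/\Gamma)^{1/2}/M$, which is real
by \eqref{pos}. By \eqref{three} and \eqref{crude},
$$\frac{\mu(\hat as)}{\delta\hat a}\to s^3-s\quad\text{in }C^1[0,2];$$
the terms of degree four and higher contribute $O(M^{48}\sqrt\delta)=o(1)$. Hence
$\mu$ has a root $a=\hat a(1+o(1))$, at which $\partial_a\mu=2\delta(1+o(1))$. Let
$y_0=y(a)$. By \eqref{res}, $\|\cE(y_0)\|_{3/M}=O(\delta^{N/3})$.

We show next that
\begin{equation}
\|\cT_{y_0}^{-1}\|_{X_\rho\to X_\rho}=O(1/\delta)\quad\text{for }0\le\rho\le3/M.
\label{inv}
\end{equation}
By \eqref{lip} and \eqref{tTheta}, $\tilde\cT_{y_0}-\tilde\cT_Y=O(M^7a)=o(1)$, so$\tilde\cT_{y_0}^{-1}$ is bounded. For $v\in X_\rho$, let $\ell(v)$ be the
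coefficient $\eta_K$ of $\tilde\cL_{y_0}^{-1}v$. This functional is bounded, and
$\ell(e)=1+o(1)$. By the rank-one formula \eqref{rank}, it suffices to prove that
$\Pi\equiv1-(1+\delta)\ell(e)\asymp\delta$.

Let $(\eta,\dot c)$ be the normal component of $\partial_az$, now in the frame of
$y_0$, together with $\partial_ac$. Then $\eta_K=1+o(1)$. Differentiate
\eqref{mod} in $a$ and apply the Lemma at $y_0$. The truncation error and the term
$\mathcal R$ are both $o(\delta)$, so that
$$\cL_{y_0}(\eta,\dot c)=\partial_a\mu\,\big(e+o(1)\big).$$
Add $(1+\delta)\eta_Ke$ to both sides and apply $\ell$. The result is
$\Pi\eta_K=\partial_a\mu\,(\ell(e)+o(1))$. Thus $\Pi=2\delta(1+o(1))$, and
\eqref{inv} follows.

We now run Newton's method from $y_0$, with the widths $\rho_n=(1+2^{1-n})/M$. Put
$\epsilon_n=\|\cE(y_n)\|_{\rho_n}$. Define $y_{n+1}-y_n$ by solving
\eqref{nor}--\eqref{tan} at $y_n$ with $h=-E(y_n)$ and
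$\av\eta=-\mathcal A(y_n)$. Suppose that $y_n\in\cU_{\rho_n}$ and that \eqref{inv}
holds at $y_n$, with twice the constant, for $\rho\le\rho_n$. The operators
$\Lambda^{-1}$, $D^{-1}$ and the derivatives are estimated by \eqref{Theta} and
\eqref{d1}, with a loss of width $\asymp2^{-n}/M$. The new error consists of
\eqref{rem} and a second-order Taylor remainder. Hence, for large $M$,
$$|y_{n+1}-y_n|_{\rho_{n+1}}\le B_n\epsilon_n,\qquad
\epsilon_{n+1}\le B_n\epsilon_n^2,\qquad B_n=\delta^{-\gamma}e^{\gamma n^2}.$$
Here the integer $\gamma$ depends only on $w$, and we take it so large that also
$\Theta(1/M)\le\delta^{-\gamma}$. It follows that
$\epsilon_n\le(C\delta^{-\gamma}\epsilon_0)^{2^n}$.

Fix $N=9\gamma+9$. Then $\sum B_n\epsilon_n\le\delta^{\gamma+2}$ for large $M$. So
the iterates stay in $\cU_{\rho_n}$, and $\cT_{y_n}-\cT_{y_0}=O(\delta^2)$ by
\eqref{lip}. This closes the induction. The limit $Y_*$ is an analytic solution,
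it is nondegenerate, and $|Y_*-y_0|_{1/M}\le\delta^{\gamma+2}=o(a)$. Finally,
\eqref{claim} follows from \eqref{crude} and \eqref{z1}. The Claim is proved.

\step{6. Infinitely many waves.} We decrease $\varepsilon_0$, if necessary, so
that $|z'|$ and $(\arg z)'$ lie between $3/4$ and $5/4$ on $\cU_0$. Starting from
the circle $Y_0$, we obtain $Y_{j+1}$ from $Y_j=(Z_j,c_j)$ by the Claim. Denote by
$m_j$ and $a_j$ the values of $M$ and $a$ used at this stage, and by $\varrho_j$
the polar radius of $Z_j$.

The function $|x|-\varrho_j(\arg x)$ vanishes on the curve $Z_j$, and its gradient
has length at least $1$. Evaluate it, at a fixed time, at those points of
$Z_{j+1}$ where $\varphi\in\pi\Z$. By \eqref{claim}, if $m_j$ is large, then at
every time
\begin{equation}
\begin{minipage}{0.85\textwidth}
$\varrho_{j+1}-\varrho_j$ has alternating signs, and modulus at least
$\frac32a_j$, at a cyclic sequence of angles with gaps of at most $4/m_j$.
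\end{minipage}\label{alt}
\end{equation}
Put $r_j=r$ and $d_j=A$ in case (a). Put $r_j=r+j$ and
$d_j=\lceil\sqrt{m_j}\,\rceil$ in case (b). We take $m_j>j$ so large that, in
addition,
\begin{gather}
|c_{j+1}-c_j|+\sum_k(1+|k|)^{r_j}|(Z_{j+1}-Z_j)_k|
\le2^{-j-2}\min(\varepsilon,\varepsilon_0),\label{c1}\\
\sup|\varrho_{j+1}-\varrho_j|\le2^{-j-1}a_i\quad\text{for all }i<j,\label{c2}\\
a_j(m_j/2)^{d_j}\ge j^{d_j}d_j!+\sup|\partial_\theta^{d_j}\varrho_j|.\label{c3}
\end{gather}
This is possible. The left side of \eqref{c1} is
$O(m_j^{r_j+6}w(m_j)^{1/2})=o(1)$, and that of \eqref{c2} is $o(1)$ as well. In
case (a) the left side of \eqref{c3} tends to infinity and the right side is
fixed. In case (b) the $d_j$-th root of the left side is $\asymp m_j$, while that
of the right side is $O(\sqrt{m_j})$ because $\varrho_j$ is analytic.

By \eqref{c1}, all $Y_j$ lie in $\cU_0$, so the construction never stops. They
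converge to a solution of \eqref{E} which is $\varepsilon$-close to the circle in
$C^r$, and which is $C^\infty$ in case (b). Let $\varrho$ be its polar radius. By
\eqref{c2}, the function $\varrho-\varrho_j$ has the property \eqref{alt} with
$a_j$ in place of $\frac32a_j$.

Fix a time and an interval $I$ on which $\varrho$ is $C^A$ in case (a), or an
arbitrary interval $I$ in case (b). For large $j$ it contains $d_j+1$ consecutive
angles of \eqref{alt}. Write $d=d_j$ and form the $d$-th divided difference of
$\varrho-\varrho_j$ at these angles. All its terms have the same sign, whence
$$\sup_I|\partial_\theta^d(\varrho-\varrho_j)|\ge
d!\sum_{i=0}^d\frac{a_j\,(m_j/4)^d}{i!\,(d-i)!}=a_j(m_j/2)^d.$$
By \eqref{c3}, $\sup_I|\partial_\theta^{d_j}\varrho|\ge j^{d_j}d_j!$ for all large
$j$. Applied to compact intervals, this rules out $C^A$ regularity in case (a) and
analyticity in case (b). The theorem is proved.\hfill$\square$

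\section{Concluding remarks}\label{s:end}

The absence of derivative loss in Lagrangian variables was used twice. It makes
the normal part \eqref{nor} of the linearized equation a fixed multiplier plus a
smoothing operator, at every solution. The resonances therefore do not move when a
wave is added, and the frequencies can be chosen once and for all. It also gives
property (iii) of Step~4, thanks to which the nonlocal response of the patch to a
short wave does not affect $\Gamma$. The remaining ingredient is a sign. Each wave
has a frequency below $\frac12$, and by \eqref{Gamma} such a wave can only increase
the coefficient that governs the next one.

Our examples agree with the analyticity of individual trajectories, which is known
for patches in the plane \cite{BM}. The function $z$ is then analytic along every
line of direction $(\Omega,\nu)$ in $\T^2$, and each such line is dense. The waves
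have unbounded wavenumbers, but a particle feels every one of them at a frequency
close to $\frac12$.

The theorem has three limitations. The vorticity is discontinuous, and we do not
decide whether the regular level curves of a \emph{smooth} time-periodic vorticity
are analytic. The frequencies of Step~1 are exceptional, and we make no claim about
the patches of \cite{BHM,HR,HHM,FHM}. Lastly, we do not prescribe $c$. For
$R<\infty$ this is immaterial, but in the whole plane a patch in irrotational fluid
is obtained only as a flow that is periodic in a rotating frame.

\end{document}
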